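\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\EE{{\mathbb E}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\Acal{{\mathcal A}}
\def\Ccal{{\mathcal C}}
\def\Hcal{{\mathcal H}}
\def\Kcal{{\mathcal K}}
\def\Mcal{{\mathcal M}}
\def\Ocal{{\mathcal O}}
\def\Xcal{{\mathcal X}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\End{\operatorname{End}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\rk{\operatorname{rk}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Complete subvarieties of codimension $g$]{The Complete Subvarieties of Codimension $g$\\ of the Moduli Space of Abelian Varieties}
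\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every prime $p$ and every $g\geq 4$ the locus of $p$-rank zero is the only complete subvariety of codimension $g$ of the moduli space of principally polarized abelian varieties of dimension $g$ in characteristic $p$. This answers a question of Keel and Sadun. The bound on $g$ is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Acal_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ over an algebraically closed field $k$. It has dimension $g(g+1)/2$ and is not complete. For an abelian scheme $A/S$ we write $\EE=\EE_A$ for the Hodge bundle, the dual of $\Lie A$, and $\lambda_i$ for its Chern classes. Van der Geer \cite{vdG} showed that on $\Acal_g$, with rational coefficients,
\begin{equation}\label{rel}
c(\EE)\,c(\EE^\vee)=1,\qquad \lambda_g=0 .
\end{equation}
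The graded ring defined by these relations has top degree
$$
N=g(g-1)/2,
$$
and $\lambda_1^N$ spans its top part. As $\lambda_1$ is ample, a complete subvariety of $\Acal_g$ has dimension at most $N$, that is, codimension at least $g$.

In characteristic zero this bound is not attained for $g\geq 3$. This was conjectured by Oort and proved by Keel and Sadun \cite{KS}, and the true maximum was found in \cite{GMST}. In characteristic $p$ the bound is attained by the locus $V_0$ of abelian varieties of $p$-rank zero \cite{O1,Ko}, which is irreducible for $g\geq3$ \cite{CO}. Oort observed that the uniqueness of this example would imply the result in characteristic zero, and Keel and Sadun asked whether it is the only one \cite[Question 7.2]{KS}. We prove that \emph{for all $p$ and all $g\geq 4$ the only complete subvariety of codimension $g$ is $V_0$} (Theorem \ref{main}). For $g=2$ and $g=3$ there are others.

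The proof in \cite{KS} uses the curvature of $\EE$, which in characteristic $p$ is not even nef. We use instead that the top Chern class of the Hodge bundle is torsion for every abelian scheme, principally polarized or not \cite[Prop.~2.7]{EG}. In the second section we apply this to quotients by subgroups of order $p$. This controls the behaviour of the degree of a complete family of dimension $N$ under isogenies. In the third and fourth sections we exclude the generic $p$-ranks $1,\dots,g-3$ by a descent. The three remaining $p$-ranks are treated in the last four sections, by applying the Hodge index theorem to the poles of the $p$-adic periods of the family.

\section{A relation for subgroups of order $p$}

Until Theorem \ref{main} we assume that $k=\overline{\FF}_p$ and $g\geq4$, and we add a level structure prime to $p$ so that $\Acal_g$ is a fine moduli space. A \emph{family} is an abelian scheme $A$ of relative dimension $g$ over a projective variety $S$. We put $K=k(S)$, and `generic' refers to the fibre over $\bar K$. The class $\lambda=\lambda_A=c_1(\EE_A)$ is the pullback of an ample class on a moduli space \cite{MB2}, and the \emph{degree} of the family is $\deg A=\lambda^{\dim S}$. We freely replace $S$ by an alteration, dividing intersection numbers by its degree. In this way generic subspaces of vector bundles extend to subbundles, and generic isogenies extend to isogenies of families.

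A principally polarized family is called \emph{maximal} if $\dim S=N$ and $\deg A>0$. We write $f$ for the generic $p$-rank and put $h=g-f$. Our aim is to show that $f=0$ for every maximal family.

Let $A$ be a principally polarized family, $H\subset A$ a finite flat subgroup of order $p$, and $B=A/H$. By \cite{OT}, $H$ is given by a line bundle $L$ with maps $L^p\to L\to L^p$. The first map is the co-Lie complex of $H$, and the second is invertible exactly where $H$ is multiplicative. The Cartier dual of $H$ has line bundle $L^{-1}$, and a homomorphism $H'\to H$ induces a map $L\to L'$. We put $l=c_1(L)$ and
$$
P(t)=t^{g-1}+\lambda_1t^{g-2}+\dots+\lambda_{g-1}.
$$

\begin{lemma}\label{two}
We have $\lambda_B=\lambda+(p-1)l$ and $lP(-l)=lP(pl)=0$.
\end{lemma}
\begin{proof}
The isogenies $B^\vee\to A\to B$ give $[\EE_B]=[\EE]-[L]+[L^p]$ and $[\EE_{B^\vee}]=[\EE]+[L^{-1}]-[L^{-p}]$. Since $\lambda_g=0$ it follows that
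$$
c_g(\EE_B)=(p-1)\,lP(-l),\qquad c_g(\EE_{B^\vee})=(p-1)\,lP(pl).
$$
Both classes vanish by \cite[Prop.~2.7]{EG}.
\end{proof}

\begin{proposition}\label{numbers}
Every monomial in $\lambda$ and $l$ of degree $>N$ vanishes. Every monomial of degree $N$ that involves $l$ is a multiple of $l\lambda^{N-1}$, by a factor depending only on $g$ and $p$. In particular there are such constants $\beta$ and $\gamma$ with
$$
\lambda_B^N-\lambda^N=\beta\, l\lambda^{N-1},\qquad l\lambda_B^{N-1}=\gamma\, l\lambda^{N-1}.
$$
Moreover $l^2\lambda^{N-2}=\frac{p-1}{2p}\,l\lambda^{N-1}$.
\end{proposition}
\begin{proof}
Put $m=g-1$ and let $R=\QQ[\lambda_1,\dots,\lambda_m]/(r_1,\dots,r_m)$ be the ring defined by (\ref{rel}), with $r_j$ of degree $2j$. By Lemma \ref{two} multiplication by $l$ factors through the Artin ring $R'=R[l]/(P(-l),P(pl))$. Modulo $r_1,\dots,r_{m-1}$ we have $P(t)P(-t)=\pm t^{2m}\pm r_m$. Taking $t=l$ and $t=pl$ we see that the relation $r_m$ is redundant in $R'$. So $R'$ is a complete intersection, with generators of degrees $1,1,2,\dots,m$ and relations of degrees $2,4,\dots,2m-2,m,m$. Hence its top degree is $N-1$ and its top part has dimension one.

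Let $c(t)=\sum\lambda_it^i$ and let $\Theta_j$ be the part of degree $j$ of $\Theta=c(1)c(-1/p)$. The products $c(-1)\Theta=c(-1/p)$ and $c(1/p)\Theta=c(1)$ vanish in degrees $>m$. Therefore the $R$-linear map $l^j\mapsto\Theta_{j+1}$ is well defined on $R'$. We have $\Theta_1=(1-1/p)\lambda$ and $\Theta_2=\frac12(1-1/p)^2\lambda^2$. So $\lambda^{N-1}$ spans the top part of $R'$, and the last formula follows.
\end{proof}

We now consider subgroups isomorphic to $\alpha_p$. Let $\Hcal\subset\Lie A$ be a subbundle killed by the $p$-operation, $H$ the corresponding subgroup and $B=A/H$. The image $\Hcal^\perp$ of $\Lie B^\vee\to\Lie A$ is a subbundle with quotient $F^*\Hcal^\vee$, and it contains the image of the $p$-operation. Let $\Kcal$ be the subbundle which is generically the whole kernel of the $p$-operation; its rank is the generic $a$-number. Then $\Kcal^\perp$ is generically the image of the $p$-operation, and $\Kcal\to F^*\Kcal^\vee$ is a form on $\Kcal$, linear in one variable and $p$-linear in the other.

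The bundle of lines $\PP(\Kcal)$ parametrizes subgroups $H\cong\alpha_p$, with $L=\Ocal(1)$. We call $H$ \emph{isotropic} if $\Lie H\subset(\Lie H)^\perp$. This means that the kernel of $B^\vee\to B$ is $\alpha_p^2$. The isotropic subgroups are the zeros of a section of $L^{p+1}$.

\begin{lemma}\label{anumber}
Let $A/T$ be a principally polarized family of positive degree with generic $a$-number $a\geq2$, and let $n=\dim\PP(\Kcal)=\dim T+a-1$. Then $n\leq N$. If $n=N$ then $a=2$. If $n\geq N-1$ then the form on $\Kcal$ is not zero.
\end{lemma}
\begin{proof}
We have $l^{a-1}\lambda^{\dim T}>0$ on $\PP(\Kcal)$, so the first two statements follow from Proposition \ref{numbers}.

Suppose that the form is zero. Then $\Kcal\subset\Kcal^\perp$, and the Chern roots of $\EE$ are $l_1,\dots,l_a$, $-pl_1,\dots,-pl_a$ and further roots $y_1,\dots,y_{g-2a}$. Let $R(g,a)$ be the ring generated by the elementary symmetric functions of the $l_i$ and of the $y_j$, subject to
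$$
\Pi(s):=\prod_i(1-l_i^2s)(1-p^2l_i^2s)\prod_j(1-y_j^2s)=1 .
$$
The coefficients of $s,\dots,s^{g-a}$ form a regular sequence. Indeed, $\Pi(s)/\Pi(p^2s)$ is a quotient of polynomials of degree $\leq g-a$. At a common zero of these coefficients it therefore equals $1$, which forces $\Pi=1$. So $R(g,a)$ vanishes in degrees above
$$
t(g,a)=g(g+1)/2-a^2-a(a+1)/2 .
$$
Up to a constant $\lambda_g=u^2v$ with $u=\prod l_i$ and $v=\prod y_j$. The quotients of $R(g,a)$ by $u$ and by $v$ are $R(g-2,a-1)$ and $R(g-1,a)$, the latter being zero if $g=2a$. Hence $R(g,a)/(\lambda_g)$ vanishes in degrees above $\max\bigl(t(g-2,a-1)+a,\ t(g-1,a)+2a\bigr)$. For $a\geq2$ and $g\geq2a$ this is less than $N-a$. Thus $\dim T<N-a$, that is, $n<N-1$.
\end{proof}

\section{The degrees of the families in a chain of lines}

Let $H\cong\alpha_p$ be isotropic. As in the construction of Moret-Bailly \cite{MB1}, the quotients of $B^\vee$ by the subgroups of order $p$ of $\ker(B^\vee\to B)\cong\alpha_p^2$ are principally polarized and are parametrized by $\PP^1$. We call this a \emph{line}. Each member has an isotropic subgroup with quotient $B$. On a line $l$ has degree $-1$ and $\lambda$ has degree $p-1$.

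If $B$ varies over a base $S$ of dimension $N-1$, the lines form a $\PP^1$-bundle $X\to S$ on which $\lambda_B^N=0$. Writing $\deg X$ for the degree of the principally polarized family on $X$, Proposition \ref{numbers} gives
\begin{equation}\label{lines}
\deg X=-\beta\, l\lambda^{N-1},\qquad \gamma\deg X=\beta\deg B .
\end{equation}
Suppose that $\deg X>0$. Then $\deg B>0$, because $B$ determines the line, and the generic $a$-number on $X$ is $1$ by Lemma \ref{anumber}. The locus where $a\geq2$ is the zero divisor of the determinant of the $p$-operation $F^*(\Lie A/\Lie H)\to(\Lie H)^\perp$. Its class is
\begin{equation}\label{nodes}
(p-1)\lambda-2p\,l ,
\end{equation}
which has degree $p^2+1$ on a line. Its points on the generic line will be called \emph{nodes}. A node is a principally polarized family over $S$.

Let $E$ be a supersingular elliptic curve and let $G_1$ be the formal group of dimension $1$ and height $h$. We put $G^{\rm loc}=E[p^\infty]^h$ for $h\leq2$ and $G^{\rm loc}=G_1\times G_1^\vee$ for $h\geq3$, and
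$$
G_f^{\rm st}=\mu_{p^\infty}^f\times G^{\rm loc}\times(\QQ_p/\ZZ_p)^f .
$$

\begin{lemma}\label{sweep}
The image $Z\subset\Acal_g$ of a maximal family with $h\geq2$ is the image of a family of lines $X$ as above. Every node of $X$ has positive degree and generic $p$-divisible group $G_f^{\rm st}$.
\end{lemma}
\begin{proof}
The generic $a$-number is $1$. So the nilpotent part of the $p$-operation is one Jordan block of size $h\geq2$, and the unique $\alpha_p$ is isotropic. The resulting lines sweep out a complete irreducible variety containing $Z$, hence equal to $Z$. The lines through the points of a general hyperplane section of $Z$ give $X$.

Let $T\subset\Acal_g$ be the image of a node. Since $\deg B>0$, the isotropic locus in $\PP(\Kcal)$ over $T$ has dimension at least $N-1$. By Lemma \ref{anumber} the form is not zero, so $\dim\PP(\Kcal)=N$, $a=2$ and $\dim T=N-1$. For $h=2$ this finishes the proof.

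Let $h\geq3$. There are $h-1$ Ekedahl--Oort types of genus $h$ with $p$-rank $0$ and $a$-number $2$ \cite{O2}. So they are exhausted by the following pairs of cyclic words:
$$
\{F^jV^j,\,F^{h-j}V^{h-j}\}\quad(1\leq j\leq h/2),\qquad \{F^jV^{h-j},\,F^{h-j}V^j\}\quad(1\leq j<h/2).
$$
The $p$-operation has Jordan blocks of sizes $j$ and $h-j$, and as the form is not zero we have $j=1$. Now $H^\perp/H$, taken with respect to the Weil pairing, is the image of $B^\vee[p]\to B[p]$ and so is constant along a line. At a point with $a=1$ the word is $F^hV^h$, and the images of $F$ and $V$ on the Dieudonn\'e module of $H^\perp/H$ meet trivially. For the first pair of words this fails, since there $H^\perp/H$ contains $E[p]$. So we have the second pair, which is the $p$-kernel of $G_1\times G_1^\vee$. This group is minimal and hence determined by its $p$-kernel \cite{O4}.
\end{proof}

Applying this to $V_0$ we see from (\ref{lines}) that $\beta\neq0$ and $\gamma/\beta>0$.

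\begin{lemma}\label{rigid}
Let $A/S$ have positive degree and generic $p$-divisible group $G_f^{\rm st}$. Then its generic fibre is not isogenous to an abelian variety defined over a field of transcendence degree $<\dim S$. In particular all isogenous families have positive degree.
\end{lemma}
\begin{proof}
Homomorphisms of $p$-divisible groups do not change under an extension of algebraically closed fields. So if $A'$ is defined over an algebraically closed field $k'$, the kernel of an isogeny from $A'$ to the generic fibre of $A$ is defined over $k'$ as well.
\end{proof}

For the rest of this section let $h\geq3$. We use covariant Dieudonn\'e modules, with $\Lie=M/VM$. The isocrystal of $G_1\times G_1^\vee$ is spanned by vectors $x_i,y_i$ ($i\in\ZZ$) with $x_{i+h}=px_i$, $y_{i+h}=py_i$ and
$$
Vx_i=x_{i+1},\quad Fx_i=x_{i+h-1},\quad Vy_i=y_{i+h-1},\quad Fy_i=y_{i+1}.
$$
The polarization is given by $\langle x_i,y_j\rangle=p^{c}$ if $i+j=ch+h-1$, all other pairings being zero. Let $M_n$ be the self-dual lattice spanned by the $x_i$ with $i\geq-n$ and the $y_j$ with $j\geq n$. Starting from a node $A_0$ with lattice $M_0$ and leaving the ordinary part unchanged, we obtain principally polarized families $A_n$ over $S$.

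The subgroups $\alpha_p$ of $A_0$ are given by the vectors $m=tx_{-1}+sy_{-1}$, and the isotropy section is $\langle Vm,pm\rangle=t^{1/p}s$. So exactly two lines pass through $A_0$. One joins it to $A_{-1}$ and is a simple zero of this section. The other joins it to $A_1$ and is a zero of order $p$. The latter consists of the lattices $M$ spanned by $M_0\cap M_1$ and $m=tx_{-1}+sy_0$. Here $M/(FM+VM)$ is generated by $m,x_0,y_1$ with the relations $t^{1/p}x_0=s^py_1=0$. So the nodes of this line are $A_0$ with multiplicity $1$ and $A_1$ with multiplicity $p^2$. The same holds for all $n$. We let $X_n$ be the family of lines joining $A_n$ to $A_{n+1}$ and put $u_n=\deg A_n>0$.

\begin{proposition}\label{recur}
Assume that there is no maximal family whose generic $p$-rank lies strictly between $0$ and $f$. Then
$$
\bigl((p^2-1)\beta+p^2+p\bigr)u_n=u_{n-1}+p^3u_{n+1}.
$$
\end{proposition}
\begin{proof}
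We intersect the divisor (\ref{nodes}) on $X_n$ with $\lambda^{N-1}$, and the isotropy divisor on the bundle $\PP(\Kcal)$ of $A_n$ with $\lambda_B^{N-1}$. If the components that do not dominate $S$ contribute nothing, Proposition \ref{numbers} and (\ref{lines}) give
$$
(p-1+2p/\beta)\deg X_n=u_n+p^2u_{n+1},\qquad (p+1)\beta\,u_n=\deg X_{n-1}+p\deg X_n,
$$
and the formula follows.

Consider a component lying over a prime divisor $S'\subset S$. The Newton polygon jumps along $S'$. For otherwise the $p$-divisible group of $A_n$ at the generic point of $S'$ would still be $G_f^{\rm st}$, since central leaves are closed in open Newton strata \cite{O3}, and the computation above would exclude such a component.

If a component of the isotropy divisor contributes, it gives by (\ref{lines}) a family of lines $X'$ of positive degree. If a component of (\ref{nodes}) contributes, it is a family of dimension $N-1$ and positive degree with $a\geq2$. By Lemma \ref{anumber} it has its own isotropy divisor, on which $\lambda_B^{N-1}\neq0$ because $\gamma\neq0$, and again we obtain such an $X'$. In both cases the generic member of $X'$ is isogenous to a fibre of $A_n$ over a point of $S'$. By Lemma \ref{sweep} the generic Newton polygon of $X'$ is determined by its $p$-rank. So this $p$-rank is less than $f$, and hence zero. Now a node of $X'$ contradicts Lemma \ref{rigid}, because $\dim S'=N-2$.
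\end{proof}

\begin{corollary}\label{beta}
We have $(p^2-1)\beta=p^{g+1}-p^2-p+p^{2-g}$. Under the assumption of Proposition \ref{recur}, $u_n$ is a linear combination of $p^{-(g+1)n}$ and $p^{(g-2)n}$.
\end{corollary}
\begin{proof}
The assumption holds for $V_0$. There $A_n^{(p^2)}=A_{n-(g-2)}$, so that $u_{n-(g-2)}=p^{2(N-1)}u_n$. Since $2(N-1)=(g+1)(g-2)$, the positive sequence $p^{(g+1)n}u_n$ is periodic. Averaging over a period shows that $p^{-(g+1)}$ is a root of the recurrence. This determines $\beta$, and the product of the two roots is $p^{-3}$.
\end{proof}

\section{A lower bound on the generic $p$-rank}

Let $A$ be a maximal family and let $H\subset A$ be generically isomorphic to $\mu_p$. The kernel $J$ of $B^\vee\to B$ is generically $\mu_p\times\ZZ/p$. If $H'\subset J$ is the closure of $\mu_p$, then $A'=B^\vee/H'$ is principally polarized. We say that $A'$ is obtained from $A$ by a \emph{step}.

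\begin{lemma}\label{step}
There are constants $\rho_+$ and $\rho_->p^2$, depending only on $g,h,p$, with the following properties.

i) We have $\deg A\leq\deg A'\leq\rho_+\deg A$. Here $\rho_+<p^{g+1}$ for $h=0$, $\rho_+<p^{g+2}$ for $h=1$, and $\rho_+<p^{g+h}$ for $h\geq2$.

ii) If $A$ has a fibre of $p$-rank zero, then $\deg A'\geq\rho_-\deg A$.
\end{lemma}
\begin{proof}
Let $l'$ be the class of $H'$. The projection $H'\to H$ and the map $H^{(p)}\to H'$ induced by the Verschiebung of $J$ are generically isomorphisms. So $l$, $l'-l$ and $pl-l'$ are effective. The kernel of $A'\to B$ is dual to $H'$ and has class $-l'$. Proposition \ref{numbers}, applied to $A$ and to $A'$, gives $\deg A'-\deg A=(\beta/\gamma)(l+l')\lambda_B^{N-1}$. With $\tau=l\lambda^{N-1}/\lambda^N$ we obtain
$$
1+2\beta\tau\leq\deg A'/\deg A\leq1+(p+1)\beta\tau .
$$

For a bundle put $\sigma=-c_1\lambda^{N-1}/\lambda^N$. Let $\Mcal_j\subset\Lie A$ be the subbundle which is generically the image of the $j$-th power of the $p$-operation. This operation is generically bijective on $\Mcal_h/\Lie H$, so $\tau\leq\sigma(\Mcal_h)$. For $h=0$ this says $\tau\leq1$. For $h\geq1$ the bundle $\Kcal$ has rank one; put $t=\sigma(\Kcal)$. From $\Mcal_1=\Kcal^\perp$ and the generically bijective maps $F^*(\Mcal_j/\Kcal)\to\Mcal_{j+1}$ we get
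$$
\sigma(\Mcal_1)=1+pt,\qquad \sigma(\Mcal_{j+1})\leq p\,(\sigma(\Mcal_j)-t)\quad(0\leq j<h).
$$
For $h=1$ this gives $\tau\leq(p+1)/2<p$. For $h\geq2$ we have $t=-1/\beta<0$ by (\ref{lines}), and induction gives $\sigma(\Mcal_j)\leq p^{j-1}+pt$, so that $\tau\leq p^{h-1}$. Since $(p+1)\beta<p^{g+1}-1$, this proves i).

In case ii) the canonical section of $L^{p-1}=\det\EE_B\otimes\det\EE_A^{-1}$ has a zero. This bundle comes from the product of the moduli spaces of $A$ and $B$, where $\lambda+\lambda_B$ is ample. Hence $l(\lambda+\lambda_B)^{N-1}>0$, and $\tau>0$ by Proposition \ref{numbers}. The Hodge index theorem and the last formula of that proposition give $\tau^2\geq\frac{p-1}{2p}\tau$. So we may take $\rho_-=1+(p-1)\beta/p$, which exceeds $p^g/(p+1)>p^2$.
\end{proof}

\begin{proposition}\label{irred}
Let $A/S$ be a principally polarized family of positive degree with $\dim S\geq N-1$ and generic $p$-divisible group $G_f^{\rm st}$, $f\geq1$. Assume that $S$ is smooth and that the family is defined over $\FF_q$.

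i) $A[p^\infty]$ has no non-zero proper $p$-divisible subgroup over $S$.

ii) Every isoclinic $p$-divisible subgroup of $A[p^\infty]$ over $\FF_q(S)$ is multiplicative.
\end{proposition}
\begin{proof}
We first show that $\End(A)\otimes\QQ_p$ has no non-trivial idempotent. If it has one, then it has one which is fixed by the Rosati involution or satisfies $e+e^*=1$. We may replace $A$ by an isogenous principally polarized family on which $e$ is integral. For the part of slope $1/2$ this uses that hermitian forms over the quaternion division algebra over $\QQ_p$ are classified by their rank. The degree stays positive by Lemma \ref{rigid}. A summand $\Hcal'$ of the de Rham bundle $\Hcal$ cut out by $e$ satisfies $[F^*\Hcal']=[\Hcal']$, by the Hodge and conjugate filtrations, so its Chern classes vanish.

If $e+e^*=1$, then $\lambda$ is twice the first Chern class of a subbundle of such an $\Hcal'$ of rank $g$. The relations of a Grassmannian then give $\dim S\leq g^2/4<N-1$. If $e=e^*$, let $a\leq b$ be the ranks of the two summands of $\EE$. Each satisfies the first relation in (\ref{rel}), and the product of their top Chern classes is zero. Hence
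$$
\dim S\leq a(a-1)/2+b(b+1)/2=N-b(a-1),
$$
which forces $a=1$.

The generic fibre is simple, for otherwise it would be isogenous to a product defined over a field of transcendence degree $\leq N-g+1$, against Lemma \ref{rigid}. As $a=1$, its endomorphism algebra therefore contains a number field of degree $\geq g$. After an isogeny the ring of integers $\Ocal$ acts, and $\Hcal$ is locally free of rank $\leq2$ over $\Ocal\otimes\Ocal_S$. The classes of the generalized eigenbundles of $\Ocal$ are permuted by $F^*$, so their Chern classes vanish. In each of them we filter $\EE$ as in \cite{PR}, by the subbundles $\EE_i$ which are generically the kernels of the powers $\pi^i$ of a uniformizer. Then $\EE_i/\EE_{i-1}$ is a subbundle of $\pi^{-1}\EE_{i-1}/\EE_{i-1}$. The latter has the class of $\ker\pi$, hence rank $\leq2$ and vanishing Chern classes. So $\lambda$ is a sum of at most $g$ classes of square zero, and $\dim S\leq g<N-1$, a contradiction.

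Let $\Mcal$ be the contravariant $F$-isocrystal of $A$ on a dense open subset where the slopes are constant. As an overconvergent $F$-isocrystal it is semisimple (\cite{Pa} and the proof of \cite[Thm.~5.1.6]{DA}), with endomorphism algebra $\End(A)\otimes\QQ_p$ \cite[Thm.~2.6]{dJ}. So it is irreducible, which gives i).

By \cite[Thm.~1.2.2]{DA} a convergent sub-$F$-isocrystal of $\Mcal$ has the same minimal slope as the smallest overconvergent one containing it. Thus every non-zero one has a part of slope $0$. A subgroup as in ii) extends, up to isogeny, over our open subset: its image in the isoclinic quotient of the slope filtration is given by a subrepresentation of the fundamental group, and the splitting extends by \cite{dJ}. Its dual is a quotient of $A[p^\infty]$ and so gives a sub-$F$-isocrystal of $\Mcal$. Hence the dual is \'etale.
\end{proof}

\begin{proposition}\label{small}
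There is no maximal family with $1\leq f\leq g-3$.
\end{proposition}
\begin{proof}
Take one with $f$ minimal, so that Corollary \ref{beta} applies. By (\ref{nodes}) the degree of a node is at most a fixed multiple of the degree of its family of lines. The Frobenius twist $A_{j(h-2)}^{(p^{2j})}$ is a node of a family of lines obtained from $X_0$ by $fj$ steps. Lemma \ref{step} therefore gives
$$
p^{(g+1)(g-2)j}\,u_{j(h-2)}\leq C\,p^{(g^2-h^2)j}.
$$
But $(g+1)(g-2)+(g-2)(h-2)\geq g^2-4>g^2-h^2$. So the term $p^{(g-2)n}$ does not occur, and $u_n=u_0\,p^{-(g+1)n}$.

Let $Y_n\subset\Acal_g$ be the image of $A_n$ and let $K_n\subset\bar K$ be its function field. In $\PP(\Lie A_n)$ over $K_n$ the equation $v^{[p]}=0$ defines $\PP(\Kcal)$ with multiplicity $p^{g-2}$. Hence the subgroup leading to $A_{n+1}$ is an isolated point of length $p^{g-1}$ of the $K_n$-scheme of isotropic subgroups. On the corresponding line $A_{n+1}$ is a node of multiplicity $p^2$. It follows that $[K_nK_{n+1}:K_n]\leq p^{g+1}$, and so
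$$
\frac{\deg Y_{n+1}}{\deg Y_n}=\frac{u_{n+1}}{u_n}\cdot\frac{[K_nK_{n+1}:K_n]}{[K_nK_{n+1}:K_{n+1}]}\leq\frac1{[K_nK_{n+1}:K_{n+1}]}.
$$
The positive integers $\deg Y_n$ are thus eventually constant, and from then on $K_n\subset K_{n+1}$.

The passage from $Y_n$ to $Y_{n+1}$ is canonical, so all $Y_n$ are defined over one finite field $\FF_q$. As their degrees are bounded for $n\geq0$, one of them occurs for infinitely many $n\geq0$, and we renumber so that it is $Y_0$. Then all $A_{-j}$ with $j\geq0$ are defined over $K_0$. So are the quasi-isogenies $A_0\to A_{-j}$, which are determined by their compatibility with polarizations and level structures. The subgroups of $A_0$ given by the lattices $M_0+M_{-j}$ are therefore defined over $K_0$. Their union is $G_1^\vee$, which being canonical is defined over $\FF_q(Y_0)$. This contradicts Proposition \ref{irred} ii).
\end{proof}

We shall use the generalized Hasse invariants \cite[Thm.~A and \S1.6]{Bo}: on the union of the Ekedahl--Oort strata of dimension $\leq j$ a positive power of $\det\EE$ has a section which vanishes exactly on the strata of dimension $<j$.

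\begin{lemma}\label{meets}
A maximal family with $h\leq1$ has a fibre of $p$-rank zero.
\end{lemma}
\begin{proof}
Suppose not. Let $Z'$ be the normalization of the image of the family in a finite extension of $K$ over which the multiplicative part of $A[p^n]$ is split. Let $\Sigma\subset Z'$ be the inverse image of the strata of dimension $\leq g+1$. It is an intersection of $N-1$ ample divisors, so it is connected and meets every prime divisor. Its points have $p$-rank one, since strata of $p$-rank $\geq2$ have dimension at least $2g-1$.

The unique $\mu_{p^n}$ in the fibre at a point of $\Sigma$ extends to a neighbourhood and singles out a subgroup of the generic fibre. By connectedness this subgroup is independent of the point. So it extends outside a subset of codimension $2$. By normality the homomorphism $\mu_{p^n}\to A$ extends to $Z'$, and by rigidity it is an embedding everywhere. These subgroups are unique, so they descend to a $p$-divisible subgroup of height one over $S$. This contradicts Proposition \ref{irred} i).
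\end{proof}

\section{The poles of the periods}

From now on we suppose that there is a maximal family with $h\leq2$. We let $A/S$ be this family if $h\leq1$, and one of its nodes if $h=2$. We have $f\geq2$, and $d=\dim S$ is given by
\begin{equation}\label{dim}
2d=f(f+2h-1).
\end{equation}
Let $S$ be smooth and let $\Delta$ be a very ample divisor with complement $\Spec R$. Let $\bar R$ be the integral closure of $R$ in $\bar K$. For $\Delta$ large enough $A[p^\infty]$ is isomorphic to $G_f^{\rm st}$ over $\bar R$, see \cite{O3}.

Let $\Xcal$ be the compact space of real semivaluations $\nu$ of $\bar R$, trivial on $k$, with centre on $\Delta$, normalized by $\nu(\Delta)=1$. Each $\nu$ gives a complete algebraically closed valued field $\Omega_\nu$ with valuation ring $\Ocal_\nu$ and a map $\Spec\Ocal_\nu\to S$. A \emph{boundary divisor} is a $\QQ$-Cartier divisor supported over $\Delta$ on a normal alteration of $S$ that is finite over $\Spec R$. It defines a continuous function on $\Xcal$, which is $\geq0$ exactly when the divisor is effective. A \emph{limit divisor} is a uniform limit of effective nef boundary divisors; compare \cite{YZ}.

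Intersection numbers of nef boundary divisors are monotone in each factor, so they extend to limit divisors. A product of $j$ limit divisors is called zero if its product with $\Delta^{d-j}$ is zero. Since $\Delta$ is big, its product with any nef divisors is then zero. A limit divisor that is not the zero function dominates a non-zero effective divisor, and so is non-zero in this sense.

We use covariant Dieudonn\'e theory over perfect rings \cite{La} and write $\varphi$ for the Frobenius of Witt vectors. The module $M$ of $A[p^\infty]$ over $W(\bar R)$ is spanned by
$$
T^{\rm et}=\{Ve=e\},\qquad T^{\rm ss}=\{F\eps=V\eps\},\qquad T^\mu=\{Fv=v\}.
$$
The polarization makes $T^{\rm et}$ dual to $T^\mu$. The module $T^{\rm ss}$ is free of rank $h$ over the maximal order $W(\FF_{p^2})[F]$ of the quaternion algebra. Put $U=T^\mu\otimes\QQ_p$.

For lattices $\Lambda,\Lambda'\subset U$ let $A(\Lambda,\Lambda')$ be the isogenous family in which $T^\mu$ is replaced by $\Lambda$ and $T^{\rm et}$ by the dual of $\Lambda'$. Its dual is $A(\Lambda',\Lambda)$. The trivialization over $\bar R$ turns its class $\lambda$ into a nef boundary divisor $\lambda_{\Lambda,\Lambda'}$. We write $\lambda_\Lambda$ if $\Lambda'=\Lambda$. Enlarging $\Lambda=\Lambda'$ by an index $p$ is a step (for $h=2$, a step of the family of lines), and replacing it by $p^{-1}\Lambda$ is the twist by $F^2$. So Lemmas \ref{step} and \ref{meets} give, for a fixed lattice $\Lambda_0$,
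\begin{align}
\lambda_\Lambda^d&\leq C\rho_+^{\,n}&&\text{if }[\Lambda:\Lambda_0]=p^n,\label{up}\\
\lambda_\Lambda^d&\leq C\rho_-^{-n}&&\text{if }[\Lambda_0:\Lambda]=p^n\text{ and }h\leq1.\label{down}
\end{align}

We shall obtain lower bounds for $\lambda_\Lambda$ from the extension classes of the reverse slope filtration of \cite{dJ}. The estimates are of the kind known as logarithmic decay \cite{KM}, but we need them uniformly in $\nu$ and $\Lambda$.

Let $M_\nu$ be the Dieudonn\'e module over $W(\Ocal_\nu)$. For $m\in M_\nu\otimes W(\Omega_\nu)$ let $o_n(m)$ be the least $\nu(\varpi)\geq0$ such that $[\varpi]m\in M_\nu$ modulo $p^{n+1}$. In the same way, for $x=\sum p^i[x_i]$ we put $o_n(x)=\max(0,-\nu(x_0),\dots,-\nu(x_n))$. We say that an element has \emph{growth} $c$ if $o_n\leq c(n+1)$ for all $n$. Sums and products of elements of growth $O(c)$ have growth $O(c)$. If $x\in W(\Ocal_\nu)$, then $x^{-1}$ has growth $\nu(x_0)$. Since $o_n(Vm)\leq o_n(m)/p$, we have $T^{\rm et}\subset M_\nu$.

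Let $e_1,\dots,e_f$ be a basis of $T^{\rm et}$. For large $c$ the twist of $M/pM$ by $\Ocal(c\Delta)$ is globally generated on the perfection of $S$ and has no $H^1$ there, as one sees from a long resolution by sums of line bundles and Serre vanishing. Its sections therefore lift to the twist of $M$ by the Teichm\"uller lift of $\Ocal(c\Delta)$. So there are $m_1,\dots,m_f\in M$ with all $o_n(m_j)$ uniformly bounded on $\Xcal$, such that $\det\langle e_i,m_j\rangle$ is non-zero modulo $p$. After enlarging $\Delta$ it is a unit. For $v\in U$ let $\tilde v$ be the combination of the $m_j$ with $\langle e_i,\tilde v\rangle=\langle e_i,v\rangle$ for all $i$. For $\eps\in T^{\rm ss}$ we put
$$
x(v,\eps)=\langle\eps,\tilde v\rangle=\sum p^n[x_n],\qquad \xi_n(v,\eps)=x_n^{p^{-2n}}\in\bar R .
$$
We write $\xi\sim\xi'$ at $\nu$ if $\nu(\xi-\xi')>\nu(\xi)$.

\begin{lemma}\label{poles}
i) The polar divisors of the functions $\xi_n(v,\eps)$ converge to a limit divisor $D(v,\eps)$ of square zero. Given $\delta>0$, for all large $n$ we have $-\nu(\xi_n)=D(v,\eps)$ and $\xi_{n+1}\sim\xi_n$ wherever $D(v,\eps)\geq\delta$.

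ii) The leading term $\xi(v,\eps)$ so defined is additive in $v$ and in $\eps$, up to terms of smaller pole order than the larger summand. Moreover $\xi(pv,\eps)\sim\xi(v,\eps)^{1/p^2}$, $\xi(v,F\eps)\sim\xi(v,\eps)^{1/p}$, and $\xi(v,[c]\eps)=c\,\xi(v,\eps)$ for $c\in\FF_{p^2}$.

iii) We have $D(v,\eps)\leq C\lambda_\Lambda$ for $v\in\Lambda$, with $C$ depending only on $g$ and $p$.

iv) If $D(v,\eps)$ vanishes at $\nu$ for all $v$, then $\eps\in M_\nu$.
\end{lemma}
\begin{proof}
Fix $\nu$, let $v\in T^\mu$, and scale the $m_j$ into $M_\nu$. Let $\eta$ be the valuation of $\det\langle e_i,m_j\rangle$ modulo $p$; it is bounded on $\Xcal$. The vector $\tilde v$ has growth $O(\eta)$, and so has the projection $\pi$ onto the orthogonal complement of the $e_i$ and the $m_j$. If $v_i$ is the basis dual to $e_i$, then
\begin{equation}\label{proj}
\eps=\pi\eps+\sum x(v_i,\eps)\,e_i .
\end{equation}
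The $\varphi^{-2}$-linear operator $p^{-1}\pi V^2\pi$ has a matrix with entries in $W(\Omega_\nu)$ of growth $O(\eta)$, and it fixes $\pi\eps$. Hence $o_n(\pi\eps)\leq O(\eta)(n+1)+p^{-2}o_n(\pi\eps)$, so $\pi\eps$ has growth $O(\eta)$. The vector $\tilde v-F^2\tilde v$ is orthogonal to $T^{\rm et}$. Therefore, with $x=x(v,\eps)$,
$$
x-p\varphi^2x=\langle\eps,\tilde v-F^2\tilde v\rangle=\langle\pi\eps,\tilde v-F^2\tilde v\rangle
$$
has growth $O(\eta)$. It follows that $o_{n+1}(x)-p^2o_n(x)$ is $O(\eta(n+2))$, and is zero once $p^2o_n(x)$ exceeds this bound. So $p^{-2n}o_n(x)$ converges uniformly to a function $D(v,\eps)\leq C\eta$.

The $n$-th digit of a sum differs from the sum of the $n$-th digits by a term whose pole order is at most the larger of the two values of $o_{n-1}$. This gives the statements about $\xi_n$ in i) and the additivity in ii). A polar divisor comes from $\PP^1$, so it is nef of square zero. The remaining formulas in ii) follow because $x(v,F\eps)-p\varphi x$ has finite growth.

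Another choice of the $m_j$, or of the lattice $M_\nu$, changes $\tilde v$ by a vector of finite growth orthogonal to $T^{\rm et}$, and so does not change $D(v,\eps)$ at $\nu$. For iii) we may thus assume that $\Lambda=T^\mu$ and choose the $m_j$ with $\eta$ minimal. Modulo $p$ the $e_i$ lie in $VM_\nu/pM_\nu=\EE$, and over $\Omega_\nu$ they span the annihilator of $\Kcal$. Hence $\eta=\lambda_\Lambda(\nu)-\kappa$, where $\kappa$ is the valuation of the constant generator of $\det\Kcal^\vee$. The form on $\Kcal$ is integral and has a constant invertible matrix in a constant basis, so $\kappa\geq0$. This proves iii).

In case iv) formula (\ref{proj}) gives $p^{-2n}o_n(\eps)\to0$. From $p^j\eps=V^{2j}\eps$ we get $o_n(\eps)\leq p^{-2j}o_{n+j}(\eps)$ for all $j$, so $o_n(\eps)=0$.
\end{proof}

Let $D_v$ be the sum of the $D(v,\eps)$ over a quaternionic basis of $T^{\rm ss}$, and let $D$ be the sum of the $D_v$ over a basis of $U$. Then $D_v^{h+1}=0$ and $D_{v+w}\leq D_v+D_w$, and $D_v$ depends continuously on $v$. Let $\Xcal_0\subset\Xcal$ be the zero set of $D$.

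\begin{lemma}\label{norm}
For $\nu\in\Xcal_0$ there is an ultrametric seminorm $\|\cdot\|$ on the $\QQ_p$-vector space $\Sym^2U$ such that for all $\Lambda,\Lambda'$
$$
C^{-1}\lambda_{\Lambda,\Lambda'}(\nu)\leq\max_{v\in\Lambda,\,w\in\Lambda'}\|vw\|\leq C\lambda_{\Lambda,\Lambda'}(\nu),
$$
with $C$ depending only on $g$ and $p$.
\end{lemma}
\begin{proof}
By Lemma \ref{poles} iv) the vectors of $T^{\rm ss}$ span an orthogonal direct summand of $M_\nu$, and hence a direct summand of the module of each $A(\Lambda,\Lambda')$. We work in the complement. There $v-\tilde v$ lies in the span of $T^{\rm et}$, and we put
$$
q(v,w)=\langle v-\tilde v,w\rangle,\qquad\|vw\|=\limsup p^{-n}o_n(q(v,w)).
$$
Modulo elements of finite growth $q$ is independent of the lifts $\tilde v$. It is also symmetric modulo such elements, because
$$
0=\langle v-\tilde v,w-\tilde w\rangle=q(v,w)-q(w,v)+\langle\tilde v,\tilde w\rangle .
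$$
So we obtain a seminorm on $\Sym^2U$.

Now we measure growth in the module of $A(\Lambda,\Lambda')$. Let $w_i$ be a basis of $\Lambda'$ with dual basis $e_i$, and let $\eta$ be the valuation of $e_1\wedge\dots\wedge e_f$ modulo $p$. Then $\eta=\lambda_{\Lambda',\Lambda}(\nu)$. There is a projection $\pi$ of growth $O(\eta)$ whose kernel is spanned by the $e_i$. For $v\in\Lambda$ the vector $\tilde v=\pi v$ is fixed by $p^{-1}\pi V\pi$, so it has growth $O(\eta)$ as before. We have $v=\tilde v+\sum q_ie_i$ with $q_i=q(v,w_i)$, and $F\tilde v-\tilde v=\sum(q_i-p\varphi q_i)e_i$. So $q_i-p\varphi q_i$ has growth $O(\eta)$, and $\|vw_i\|\leq C\eta$.

Conversely, $p^jv=V^jv$ gives $o_0(v)\leq p^{-j}o_j(v)$, so $o_0(v)\leq\max\|vw_i\|$. The wedge product of the $e_i$ and a basis of $\Lambda$ generates the determinant of the module, being an eigenvector of $V$. Hence $\eta\leq f\max_{v\in\Lambda}o_0(v)$. The maximum in the statement is symmetric in $\Lambda$ and $\Lambda'$, so the lemma follows.
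\end{proof}

\section{A bound on the number of independent periods}

We use the following consequence of \cite[Thms.~2.25 and 4.6]{BH}. Consider a polynomial $P_1\cdots P_r\,(\sum s_iQ_i)^{d-r}$ with nef divisors $P_j,Q_i$, or a non-zero limit of such polynomials. It is Lorentzian, so its support is $M$-convex. Thus the maximal total degree in the variables of a subset $I$ is a submodular function of $I$. Moreover, for a chain of subsets these maxima are attained by a single monomial.

Let $r$ be maximal with $\Xi=D^r\neq0$, and put $m=d-r$. We have $r\leq hf$, so $m>0$ by (\ref{dim}).

\begin{lemma}\label{xi}
i) In a product of $\Xi$ with nef boundary divisors, the dependence on each factor is monotone with respect to inequalities that hold on $\Xcal_0$.

ii) A non-zero product of $r$ limit divisors $\leq CD$ is a positive multiple of $\Xi$, as a form on nef boundary divisors. If $D_v^j\neq0$, then $D_v^jD^{r-j}$ is such a product.
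\end{lemma}
\begin{proof}
If $Q\leq Q'$ on $\Xcal_0$, then by compactness $Q\leq Q'+\delta\Delta+C_\delta D$ for every $\delta>0$. Since $\Xi D=0$, this gives i).

Let $\Xi'$ be a product of $r-1$ limit divisors $\leq CD$ and let $P$ be another one. For any product $\Psi$ of $m-1$ nef divisors the quadratic form $\Xi'\Psi$ has at most one positive eigenvalue, and it vanishes on the span of $P$ and $D$. So $P$ and $D$ define proportional linear forms. Changing one factor of $\Psi$ at a time, among divisors $\geq\delta\Delta$, we see that $\Xi'P$ is a multiple of $\Xi'D$. This proves the first statement of ii). The second follows from $M$-convexity.
\end{proof}

For a product $t=vw\in\Sym^2U$ let $Q_{t,n}=p^{-2n}\lambda_{\Lambda,\Lambda'}$, with $\Lambda=T^\mu+p^{-n}\ZZ_pv$ and $\Lambda'=T^\mu+p^{-n}\ZZ_pw$. This divisor is nef. By Lemma \ref{norm} we have on $\Xcal_0$
$$
C^{-1}\|t\|\leq Q_{t,n}\leq C\|t\|+O(p^{-n}).
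$$
For a finite set $I$ of products let $\rk I$ be the largest $j$ for which $\Xi\,(\sum_{t\in I}Q_{t,n})^j\Delta^{m-j}$ does not tend to zero. By Lemma \ref{xi} i) these numbers are bounded, and $\rk I$ is unchanged by passing to a subsequence. It depends only on the span of $I$ and is lower semicontinuous in the elements of $I$. By \cite{BH} it is submodular. As $\lambda$ is nef and big, $\rk(\Sym^2U)=m$. Below, `almost all' refers to Haar measure on $U$.

\begin{lemma}\label{corner}
We have $\rk(v^2)\geq1$ for almost all $v$. Suppose that $\rk(vU)\leq b$ for all $v$ in a set of positive measure, where $b\leq f$. Then $m\leq b(b+1)/2$, and $U$ has a basis $v_1,\dots,v_f$ with $\rk\{v_iv_j: i,j\leq b\}=m$.
\end{lemma}
\begin{proof}
The squares of the elements of a set of positive measure span $\Sym^2U$, and $m>0$. This gives the first statement.

If $I\subset vU$ has smaller rank than $vU$, the $w$ for which adding $vw$ does not increase the rank form a proper subspace. By Fubini we can therefore choose a basis in the given set such that any $j$ entries of the $i$-th row of the matrix $(v_iv_{i'})$ have rank at least $\min(j,\rk(v_iU))$. In particular any $b$ entries have the rank of the row. By submodularity the rank does not grow when we pass from the upper left $b\times b$ corner to the first $b$ rows. These contain the first $b$ columns, so it does not grow on passing to the whole matrix either. Finally, if we add the first $b$ rows one at a time, the $i$-th one adds at most $b-(i-1)$.
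\end{proof}

\begin{proposition}\label{indep}
We have $h\neq0$ and $m\geq f(f+1)/2$. If $h=1$, then $D=0$. If $h=2$, then $D_v^2=0$ for all $v$, and either $D=0$ or $D^2\neq0$.
\end{proposition}
\begin{proof}
We first show that $\rk(vU)\geq f$ for almost all $v$. Otherwise take the basis of Lemma \ref{corner} with $b=f-1$, and let $\Lambda$ be spanned by $p^{-n}v_1,\dots,p^{-n}v_{f-1}$ and $v_f$. Some monomial of degree $r$ in the $D_{v_i}$ is non-zero, and it contains $D_{v_f}$ at most $h$ times. By Lemma \ref{poles} we have $\lambda_\Lambda\geq cp^{2n}D_{v_i}$ for $i<f$ and $\lambda_\Lambda\geq cD_{v_f}$. By Lemma \ref{norm} we have $\lambda_\Lambda\geq cp^{2n}\|v_iv_j\|$ on $\Xcal_0$ for $i,j<f$. Lemma \ref{xi} now gives
$$
\lambda_\Lambda^d\geq c\,p^{2n(r-h)}\,\Xi\lambda_\Lambda^m\geq c'\,p^{2n(d-h)} .
$$
For $h=2$ we have $2(d-2)=(g+2)(f-1)$, which contradicts (\ref{up}). For $h\leq1$ we get $\lambda_{p^n\Lambda}^d\geq c'p^{-2n}$, which contradicts (\ref{down}).

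Next let $\Lambda=T^\mu+p^{-n}\ZZ_pv$ and let $j$ be maximal with $D_v^j\neq0$. We use the product $D_v^jD^{r-j}$ and the chain $\{v^2\}\subset vU\subset\Sym^2U$ in the same way. This gives
$$
\lambda_\Lambda^d\geq c\,p^{n(2j+\rk(v^2)+\rk(vU))}.
$$
So by (\ref{up}), for almost all $v$, the integer $2j+1+\rk(vU)$ is at most $g$ if $h=0$, and at most $g+1$ if $h=1,2$. As $\rk(vU)\geq g-h$, the case $h=0$ is impossible, and in the other cases $2j\leq h$. By continuity $D_v^h=0$ for all $v$. Hence $r\leq(h-1)f$, and $m\geq f(f+1)/2$ by (\ref{dim}).

If $h=2$ and $D\neq0$, then $j=1$ outside a proper subspace of $U$, so $\rk(vU)\leq f$ for almost all $v$. Lemma \ref{corner} gives $m\leq f(f+1)/2$, and therefore $r\geq f\geq2$.
\end{proof}

\section{A linear relation between the periods}

For $h=2$ we now turn the equation $D_v^2=0$ into a linear relation over the quaternion algebra. We extend $k$ to a larger algebraically closed field $k'$ and restrict everything to the intersection of $d-2$ generic members of $|\Delta|$. By Bertini's theorem the inverse image of this surface in any alteration defined over $k$ is irreducible. So a limit divisor, or a product of two, is zero on the surface if and only if it is zero on $S$. In this section $\Xcal$ denotes the space of semivaluations of the surface.

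\begin{lemma}\label{surface}
Let $P=D(v,\eps)$ and $P'=D(v',\eps')$, with leading terms $\xi$ and $\xi'$.

i) If $PP'=0$, then at every $\nu$ where $P,P'>0$ there is a relation $\xi'^a\sim c\,\xi^b$ with $c\in k'^*$ and positive integers $a,b$.

ii) Let $PP'\neq0$, and let $\Ccal$ and $\Ccal'$ be non-empty open and closed subsets of $\{P>0\}$ and $\{P'>0\}$. Then there is a $\nu\in\Ccal\cap\Ccal'$ at which $P=P'$ and the residue of $\xi/\xi'$ is transcendental over $k'$.
\end{lemma}
\begin{proof}
i) Let $P,P'>\delta$ at $\nu$. Take $n$ large, and a smooth model with normal crossing boundary on which $\xi_n$ and $\xi_n'$ are morphisms to $\PP^1$. At the centre of $\nu$ both are monomials times units. If the centre is a closed point and the exponents are proportional, we have a relation. So if there is none, either $\nu$ itself or a monomial valuation with nearby rational weights is given by a curve $\Gamma$, along which $P,P'>\delta/2$ and on which some $\xi_n'^a/\xi_n^b$ is a non-constant function.

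For $i\geq n$ let $Q_i$ be the nef boundary divisor defined by the map $(1:\xi_i^b:\xi_i'^a)$. Its square is the sum of the non-negative terms $\operatorname{ord}_{\Gamma'}(Q_i)\,Q_i\Gamma'$. The curves $\Gamma'$ above $\Gamma$ give a positive contribution. It is independent of $i$, since $\xi_i\sim\xi_n$ and $\xi_i'\sim\xi_n'$ along them. But $Q_i$ tends to $\max(bP,aP')\leq bP+aP'$, which has square zero.

ii) For rational $\delta>0$ the function $\max(P-\delta\Delta,0)$ is a boundary divisor, by Lemma \ref{poles} i). By compactness $\Ccal\cap\{P\geq\delta\}$ is defined on a finite cover. The semivaluations of a smooth model retract onto the dual graph of its boundary with connected fibres \cite{FJ}. So the part $Q_0$ of this divisor supported on $\Ccal$ is a sum of connected components of it. It follows that $Q=\delta\Delta+Q_0$ is nef, because near its support it agrees with the nef divisor $\max(P,\delta\Delta)$.

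As $\delta\to0$, $Q$ tends to a non-zero limit divisor $\leq P$. By the Hodge index theorem this is numerically a positive multiple of $P$. We define $Q'$ in the same way and let $Q''=\max(Q,Q')$, which is nef. Then $Q''^2\geq QQ'$ is bounded away from zero. The curves along which $Q''=\delta\Delta$ contribute at most $\delta\Delta Q''$ to $Q''^2$. So for small $\delta$ there is a curve $\Gamma$ along which $Q''>\delta\Delta$ and with $Q''\Gamma>0$.

We may assume that the model resolves all these maxima and the functions $\xi_n,\xi'_n$. If $Q\neq Q'$ along $\Gamma$, then near $\Gamma$ the divisor $Q''$ is a fibre of $\xi_n$ or of $\xi'_n$, and $Q''\Gamma=0$. Hence $Q=Q'$ along $\Gamma$, and $Q''\Gamma$ is the degree of $\xi_n/\xi'_n$ on $\Gamma$. The valuation of $\Gamma$ has the required properties.
\end{proof}

\begin{proposition}\label{linear}
There is a non-zero $\eps\in T^{\rm ss}$ with $D(v,\eps)=0$ for all $v$.
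\end{proposition}
\begin{proof}
By Proposition \ref{indep} we may assume that $h=2$, that $D_u^2=0$ for all $u$, and that $D_vD_w\neq0$ for some $v,w$. Let $D_v>0$ at $\nu_1$ and $D_w>0$ at $\nu_2$. We claim that the subspaces
$$
\{\eps: D(v,\eps)(\nu_1)=0\}\quad\text{and}\quad\{\eps: D(w,\eps)(\nu_2)=0\}
$$
of $T^{\rm ss}\otimes\QQ$ are the same quaternionic line. Choose $\eps$ outside both and $\eps'$ independent of $\eps$. We write $\xi_u=\xi(u,\eps)$ and $\xi'_u=\xi(u,\eps')$. By the Hodge index theorem $D(v,\eps)$ and $D(w,\eps)$ are numerically positive multiples of $D_v$ and $D_w$, so their product is not zero.

Let $s_1$ be the ratio $D(v,\eps')/D(v,\eps)$ at $\nu_1$ and let $s_2$ be the ratio $D(w,\eps')/D(w,\eps)$ at $\nu_2$. Suppose that they are not both zero, say $s=s_1\geq s_2$. A relation as in Lemma \ref{surface} i) persists in a neighbourhood, and there is one wherever the ratio is positive. So the set $\Ccal$ where $\xi_v$ and $\xi'_v$ satisfy the same relation as at $\nu_1$ is open and closed in $\{D(v,\eps)>0\}$. If $s_2=s$ we define $\Ccal'$ in the same way for $w$. If $s_2<s$ we let $\Ccal'$ be the set where the ratio for $w$ is less than $s$, which is also open and closed.

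Take $\nu$ as in Lemma \ref{surface} ii) and let $z$ be the residue of $\xi_v/\xi_w$. At $\nu$ we have $\xi_{v+w}\sim\xi_v+\xi_w$ and $\xi'_{v+w}\sim\xi'_v+\xi'_w$. By Lemma \ref{surface} i) these two are again related. For suitable determinations of the roots this says that
$$
c_1z^s+c_2=c_3(z+1)^s ,
$$
where $\xi'_v\sim c_1\xi_v^s$, and where $\xi'_w\sim c_2\xi_w^s$ if $s_2=s$ while $c_2=0$ otherwise. After applying a power of Frobenius we may assume that $s$ is a $p$-adic unit, and differentiating then gives $s=1$. So the original $s$ is a power $p^j$ with $j\in\ZZ$, and $c_1=c_2$. In particular $s_1=s_2$.

Now we repeat this with $pv$ in place of $v$. By Lemma \ref{poles} ii) this replaces $c_1$ by $c_1^{1/p^2}$ and does not change $c_2$. Hence $c_1\in\FF_{p^2}$. Replacing $\eps'$ by $\eps'-[c_1]F^{-j}\eps$ therefore lowers both ratios. We continue in this way. The ratios become zero or run through decreasing powers of $p$, so the corrections converge, and in the limit both ratios are zero. This proves the claim.

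Letting $\nu_1$ and $\nu_2$ vary, we find that $D(v,\cdot)$ and $D(w,\cdot)$ vanish identically on one line. This line is determined by $v$. The $w$ with $D_vD_w\neq0$ form a non-empty open set and so span $U$.
\end{proof}

\section{The uniqueness of the locus of $p$-rank zero}

The vector $\eps$ of Proposition \ref{linear} is a priori defined only over a perfect ring. To descend it we need a supersingular point.

\begin{lemma}\label{superspecial}
The family $A/S$ has a superspecial fibre.
\end{lemma}
\begin{proof}
Let $J\subset A[p]$ be the flat closure of $G^{\rm loc}[p]$, and let $Q$ be the boundary divisor along which the Weil pairing on $J$ degenerates. By Lemma \ref{poles} iv) it vanishes on $\Xcal_0$, so $Q\leq\delta\Delta+C_\delta D$ for all $\delta>0$. We pass to a smooth alteration $S'$ on which the components of $Q$ are smooth. The intersection of $\Xi$ with such a component is a limit of effective classes whose degrees tend to zero. Hence $\Xi$ has degree zero on every cycle of dimension $r$ supported on $Q$.

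Outside $Q$ we have $A[p]=J\times J^\perp$. Here $J$ is superspecial and $J^\perp$ is a polarized truncated Barsotti--Tate group of genus $f$. If there is no superspecial fibre, the Ekedahl--Oort types of $J^\perp$ have lengths between $1$ and $f(f+1)/2$. On each of the corresponding strata the type of $A[p]$ is constant, so $\lambda$ is torsion there. Since $m\geq f(f+1)/2$, it follows that $\lambda^m$ is rationally equivalent to a cycle on $Q$. Then $\Xi\lambda^m=0$, which is impossible because $\lambda$ is nef and big.
\end{proof}

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $g\geq4$. Then $V_0$ is the only complete subvariety of codimension $g$ of $\Acal_g$.
\end{theorem}
\begin{proof}
Since $V_0$ is irreducible, another such subvariety would have positive generic $p$-rank. By specialization there would be one over $\overline{\FF}_p$. By Proposition \ref{small} it has $h\leq2$, and we let $A/S$ be as in Section 5, defined over $\FF_q$. By Proposition \ref{linear} and Lemma \ref{poles} iv) there is a non-zero homomorphism $\eps\colon E[p^\infty]\to A[p^\infty]$ over $\bar R$ which extends to $\Ocal_\nu$ for all $\nu$.

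Let $\nu$ lie over the valuation of $K$ obtained by blowing up a superspecial point of $S$. Let $\hat\Ocal$ be the completed valuation ring of $K$ and $t$ a uniformizer. Modulo $t$ the group $A[p^\infty]$ is the constant group $E[p^\infty]^g$. Endomorphisms of $E[p^\infty]$ over a local $k$-algebra are constant, because they commute with the square of Frobenius. So the reduction of $\eps$ modulo $t$ is defined over $k$. The locus in $\operatorname{Spf}\hat\Ocal$ to which it lifts is closed, and it lifts over the faithfully flat extension $\Ocal_\nu$. Hence $\eps$ is defined over $\hat\Ocal$.

The fraction field of $\hat\Ocal$ is separable over $K$, so $\eps$ is defined over the separable closure of $K$. The sum of the images of all such $\eps$ is stable under the Galois group of $\FF_q(S)$. It is therefore a non-zero $p$-divisible subgroup of slope $1/2$ over $\FF_q(S)$. This contradicts Proposition \ref{irred} ii).
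\end{proof}

\begin{example}
The bound on $g$ is needed. For $g=2$ the boundary of the Satake compactification has codimension $2$, so there are complete curves through every point.

For $g=3$ the locus where $a\geq2$ is a threefold, whose closure meets the boundary in the finitely many superspecial points of $\Acal_2$. A general hyperplane section of it is a complete surface with generic $p$-divisible group $\mu_{p^\infty}\times E[p^\infty]^2\times\QQ_p/\ZZ_p$. The lines through its points have general member with $a=1$. So they sweep out a complete threefold of generic $p$-rank one.
\end{example}

\begin{remark}
The class of $V_0$ is $(p-1)(p^2-1)\cdots(p^g-1)\lambda_g$ on a toroidal compactification \cite{vdG}, so its degree is unbounded in $p$. A complete subvariety of codimension $g$ in characteristic zero would have reductions of fixed degree supported on $V_0$. Thus for $g\geq4$ Theorem \ref{main} gives the proof of the theorem of Keel and Sadun that Oort had proposed.
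\end{remark}

\end{document}
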